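# Uniqueness and existence of spherical homogeneous spaces in characteristic $p\ge5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic $p\ge 5$, we prove that a spherical subgroup scheme of a reductive group is determined up to conjugacy by its $p$-spherical system. This answers a question of Knop. We also prove that all toroidal spherical varieties are locally toric, so every spherical variety has an equivariant resolution of singularities. Finally, we show that Luna's classification holds unchanged for the spaces whose Frobenius exponents are all $1$.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p\ge5$ and $G$ a connected reductive group over $k$. Subgroups are closed subgroup schemes. A homogeneous space $X=G/H$ is *spherical* if a Borel subgroup has an open orbit in it.

In characteristic $0$ these spaces are classified by Luna's homogeneous spherical data [Lu]. Uniqueness is due to Losev [Lo], and existence to Bravi–Pezzini [BP] and Cupit-Foutou [CF].

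In positive characteristic, Knop [K1] attached to $X$ a *$p$-spherical system*. It consists of Luna's invariants together with certain powers $q_{D,\alpha}$ of $p$, which we call *exponents*. He observed that this system does not determine $X$ when $p=2,3$, and asked whether it does otherwise [K1, §7]. He also pointed out that it is unknown whether orbit closures in toroidal embeddings are normal [K1, §1].

The classification results known so far in positive characteristic concern special classes:

- parabolic subgroups (Wenzel [We], Haboush–Lauritzen [HL]);
- subgroups of groups of rank one (Knop [K5]);
- reduced $H$ with $G/H$ of rank one (Knop [K2]);
- connected reductive $H$ (Knop–Röhrle [KR1, KR2]);
- horospherical $H$ (Maccan–Terpereau [MT]).

The local structure theorem of Brion–Luna–Vust [BLV] was known in general only up to a finite morphism [K4]. Exact versions were known for groups, symmetric spaces and spaces induced from them [St, DS, Ta], and for reductions modulo sufficiently large primes [BI].

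**Theorem A.** *Two spherical homogeneous $G$-spaces with the same $p$-spherical system are isomorphic.*

By Luna–Vust theory [K3], a spherical variety is therefore determined by its $p$-spherical system and its colored fan.

**Theorem B.** *Let $\overline X$ be a toroidal embedding of a spherical homogeneous space $X$. The complement of the colors in $\overline X$ is isomorphic to $Z\times\mathbb A^N$, where $Z$ is the toric variety given by the weight lattice of $X$ and the fan of $\overline X$. Consequently, all $G$-orbit closures in $\overline X$ are normal and Cohen–Macaulay, and every spherical variety has an equivariant resolution of singularities.*

Call $X$ *untwisted* if all its exponents are $1$. Let $G_{\mathbb C}$ be the complex group with the same root datum as $G$.

**Theorem C.** *For every spherical homogeneous $G_{\mathbb C}$-space there is, up to isomorphism, exactly one untwisted spherical homogeneous $G$-space with the same weight lattice, valuation cone and colors. Every untwisted space arises in this way. Thus untwisted spaces are classified by Luna's homogeneous spherical data.*

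We do not determine which twisted systems occur.

**Method.** After passing to a torus bundle, we realize $X$ as the orbit of a vector $x$ that degenerates smoothly to a sum $v$ of highest weight vectors. The components of $x$ are indexed by the cone of spherical roots. We show that the components on the extremal rays determine all the others.

The idea of studying deformations of $Gv$ comes from the characteristic $0$ moduli theory of [AB, CF, AC], and the torus bundle comes from [Lu, Br]. That theory relies on complete reducibility. We replace it by a computation of the non-reduced generic stabilizer and by a result of [BNP] on the cohomology of a maximal unipotent subgroup.

## 2. The invariants

### 2.1. Conventions and known facts

Passing to a central cover, we assume that $G$ is the product of a simply connected semisimple group $G'$ and a torus. Then $k[G]$ is factorial.

Fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$, with roots $\Phi\supset\Phi^+\supset S$, root homomorphisms $u_\beta:\mathbb G_a\to U_\beta$, and a Chevalley basis $e_\beta,h_\beta$. Since $p\ge5$, we have $[e_\beta,e_{\beta'}]\ne0$ whenever $\beta+\beta'$ is a root. For a group $L$, let $L[p^n]$ be its $n$-th Frobenius kernel, and put $L[\infty]=L$. We use a standard property of the root poset:

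**(∗)** If $\alpha\in\operatorname{supp}\beta$ and $\beta\in\Phi^+\setminus S$, then $\beta=\beta'+\eta$ with $\eta\in S$, $\beta'\in\Phi^+$ and $\alpha\in\operatorname{supp}\beta'$.

Let $X=G/H$ be spherical, with base point in the open $B^-$-orbit $X_0$. The *weight lattice* $\Xi$ consists of the characters $\chi$ for which there is a nonzero rational function $f_\chi$ with $f_\chi(bx)=\chi(b)f_\chi(x)$ for $b\in B^-$. We normalize $f_\chi$ to be $1$ at the base point. Put $\Xi_p=\Xi[1/p]$, and let $\alpha^r$ be the restriction of $\alpha^\vee$ to $\Xi$.

The set $\Delta$ of *colors* consists of the components of $X\setminus X_0$. Put $\delta_D(\chi)=\operatorname{ord}_Df_\chi$.

Through $\nu(\chi)=\nu(f_\chi)$, the $G$-invariant valuations are the linear forms that are $\le0$ on a certain cone $\mathcal C\subset\mathbb Q_{\ge0}S\cap\Xi_{\mathbb Q}$. The set $\Sigma$ of *spherical roots* consists of the primitive elements of $\mathbb ZS\cap\Xi_p$ on the extremal rays of $\mathcal C$.

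For $\alpha\in S$, let $P_\alpha\supset B^-$ be the minimal parabolic subgroup. Let $\mathbb P_\alpha=B^-\backslash P_\alpha$, a projective line with coordinate $s\mapsto B^-u_\alpha(s)$. We say that $\alpha$ *moves* $D$ if $P_\alpha D\ne D$.

The schematic preimage of $D$ in $G$ cuts out a divisor on $\mathbb P_\alpha$, namely the fibre of $P_\alpha\times^{B^-}D\to X$ over the base point. This divisor is nonzero exactly when $\alpha$ moves $D$. The multiplicity of its points is the inseparable degree $q_{D,\alpha}$ of this map. Put $\delta_D^\alpha=q_{D,\alpha}\delta_D$. There are four types of simple roots [K1, §2]:

| type | image of $(H\cap P_\alpha)_{\rm red}$ in $\mathrm{PGL}_2$ | colors moved | relations |
|---|---|---|---|
| $(p)$ | everything | none | $\alpha^r=0$ |
| $(b)$ | between a Borel subgroup and its unipotent radical | $D$, one point | $\delta_D^\alpha=\alpha^r$ |
| $(a)$ | a maximal torus | $D,D'$, one point each | $\delta^\alpha_D+\delta^\alpha_{D'}=\alpha^r$, and both are $1$ on $\alpha$ |
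| $(2a)$ | the normalizer of a maximal torus | $D$, two points | $2\delta_D^\alpha=\alpha^r$ |

Let $S^p$ be the set of roots of type $(p)$. We use the following results of Knop, which also hold in characteristic $0$.

**(F1)** [K1, 2.4, 5.3] The root $\alpha$ has type $(a)$ iff $\alpha\in\Sigma$, and type $(2a)$ iff $2\alpha\in\Sigma$. In the second case $\alpha\notin\Xi_p$, and $\alpha^r$ is even on $\Xi$.

**(F2)** [K1, 2.5, 5.4, §7] Two simple roots that move the same color are both of type $(a)$ or both of type $(b)$. Distinct roots $\alpha,\alpha'$ move the same color of type $(b)$ iff they are orthogonal and $q\alpha+q'\alpha'\in\Sigma$ for some powers $q,q'$ of $p$. Then $q^{-1}\alpha^r=q'^{-1}\alpha'^r$, and no third root moves this color.

**(F3)** [K1, 2.5, 6.4–6.6] Let $\alpha\ne\alpha'$ have type $(a)$, and let $\alpha$ move $D$. The two roots move at most one common color, and $\alpha'$ moves $D$ iff $\delta_D(\alpha')>0$. If they move no common color, then $\langle\alpha',\alpha^\vee\rangle\le\delta_D^\alpha(\alpha')\le0$.

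**(F4)** [K2, Theorem 2.3, Corollary 4.8, §7] The set $\Sigma$ is linearly independent, and each $\sigma\in\Sigma$ appears in the table below, in Bourbaki's numbering. If $H$ is reduced and connected, $\Xi$ has rank one and $\Sigma=\{\sigma\}$, then $(\mathbb Q\sigma,S^p)$ determines $H$ up to conjugacy. If moreover the support is $A_1$, then $H$ is parabolically induced from a maximal torus of $\mathrm{PGL}_2$.

| support | $\sigma$ | $\operatorname{supp}\sigma\setminus S^p$ |
|---|---|---|
| $A_1$ | $\alpha$ or $2\alpha$ | $\{\alpha\}$ |
| $A_1\times A_1$ | $\alpha+q\alpha'$, $q=p^n$ | $\{\alpha,\alpha'\}$ |
| $A_n$, $n\ge2$ | $\alpha_1+\dots+\alpha_n$ | $\{\alpha_1,\alpha_n\}$ |
| $B_n$, $n\ge2$ | $\alpha_1+\dots+\alpha_n$ | $\{\alpha_1\}$ or $\{\alpha_1,\alpha_n\}$ |
| $B_n$, $n\ge2$ | $2(\alpha_1+\dots+\alpha_n)$ | $\{\alpha_1\}$ |
| $B_3$ | $\alpha_1+2\alpha_2+3\alpha_3$ | $\{\alpha_3\}$ |
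| $C_n$, $n\ge3$ | $\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$ | $\{\alpha_2\}$ or $\{\alpha_1,\alpha_2\}$ |
| $D_n$, $n\ge3$ | $2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n$ | $\{\alpha_1\}$ |
| $F_4$ | $\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$ | $\{\alpha_4\}$ |
| $G_2$ | $2\alpha_1+\alpha_2$ or its double | $\{\alpha_1\}$ |
| $G_2$ | $\alpha_1+\alpha_2$ | $\{\alpha_1,\alpha_2\}$ |

### 2.2. Reduced stabilizers

The *isogeny datum* $I(X)$ consists of $\Xi_p$, $\Sigma$, $S^p$ and, for each $\alpha$ of type $(a)$, the unordered pair $\{\delta_D^\alpha,\delta^\alpha_{D'}\}$. We have $I(G/H)=I(G/H_{\rm red})$ by [K1, 2.2, 3.2].

By (F1)–(F3), $I(X)$ determines $\Delta$, the roots moving each color, and all $\delta_D^\alpha$. Knop's $p$-spherical system, or *system* for short, amounts to $I(X)$ together with $\Xi$ and the exponents.

**Lemma 2.1.** *If $H$ is reduced, then every color has exponent $1$ for some root moving it, and $I(X)$ determines the system.*

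*Proof.* The preimage of $D$ in $G$ is reduced and stable under the central torus. Let $f\in k[G']$ be its equation. Suppose that $p$ divides all $q_{D,\alpha}$. Then $f(u_\alpha(s)g)$ is a polynomial in $s^p$ for every $\alpha\in S$ and general $g$. So left differentiation by each $e_{\pm\alpha}$ kills $f$. These vectors generate $\operatorname{Lie}G'$, so $f$ is a $p$-th power, a contradiction.

If $D$ is moved by two roots, then $\delta_D\ne0$. So the $\delta_D^\alpha$ determine the ratios of its exponents, and hence the exponents themselves.

Finally, $\Xi$ consists of the characters $\chi$ of $T$ that lie in $\Xi_p$ and have all $\delta_D(\chi)\in\mathbb Z$. Indeed, for such $\chi$ and large $n$, factoriality shows that $f_{p^n\chi}$ is a $p^n$-th power on $G$. Its root is invariant under the reduced group $H$. ∎

### 2.3. Principal covers

Call $X$ *principal* if each color $D$ is the divisor of some $f_{\lambda_D}$. In that case we fix a basis $\Lambda$ of $\Xi$ consisting of the $\lambda_D$ and a basis of $\bigcap_D\ker\delta_D$. The elements of the latter are characters of $G$. The number $\langle\lambda_D,\alpha^\vee\rangle$ is $q_{D,\alpha}$ or $2q_{D,\alpha}$ if $\alpha$ moves $D$, and $0$ otherwise.

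For arbitrary $X$, linearize each $\mathcal O(D)$ so that the central torus fixes its canonical section. These line bundles define a torsor $\hat X\to X$ under $\mathbb T=\mathbb G_m^\Delta$. The *principal cover* $\hat X$ is a principal spherical homogeneous space for $G\times\mathbb T$, and its stabilizer projects isomorphically onto $H$.

It has the same colors, exponents, $S^p$ and $\Sigma$ as $X$ (for $\Sigma$, see [K1, 3.2]). Its lattice is $\Xi\oplus\bigoplus_D\mathbb Z\lambda_D$, where $\lambda_D$ is the weight of the canonical section of $\mathcal O(D)$. Thus the system of $X$ determines that of $\hat X$.

## 3. Local structure

This section also holds in characteristic $0$, with all finite exponents equal to $1$.

### 3.1. The orbit of highest weight vectors

Let $\Lambda$ be a linearly independent set of dominant weights. Put $\Xi=\mathbb Z\Lambda$, and let $A$ be the torus with character group $\Xi$. Define
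$$\nabla(\lambda)=\{f\in k[G]: f(bg)=\lambda(b)f(g)\text{ for }b\in B^-\},\qquad V=\bigoplus_{\lambda\in\Lambda}\nabla(\lambda),$$
with $G$ acting by right translation. Let $\tau_\lambda$ be evaluation at $1$ on $\nabla(\lambda)$. Its $G$-translates span $\nabla(\lambda)^*$. Let $v$ be the sum of the highest weight vectors, normalized by $\tau_\lambda(v)=1$.

Put $V_\gamma=\bigoplus_\lambda\nabla(\lambda)_{\lambda-\gamma}$, so that $V_0=V^U$. We write $z^\lambda$ and $z_\gamma$ for the components of $z\in V$ in $\nabla(\lambda)$ and $V_\gamma$. The $\gamma$ with $z_\gamma\neq0$ are the *depths* of $z$.

Let $V^\circ$ be the open set where all $\tau_\lambda\ne0$, and $V^\natural$ the affine subspace where all $\tau_\lambda=1$. Rescaling the components gives a retraction $z\mapsto z^\natural$ of $V^\circ$ onto $V^\natural$. For $t\in T$ put $t*z=\sum\gamma(t)^{-1}z_\gamma$. Given a cocharacter $\ell$ and a scalar $t$, put $z(t)=\sum t^{\ell(\gamma)}z_\gamma$.

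For $\alpha\in S$, let $q_\alpha$ be the largest power of $p$ that divides all $\langle\lambda,\alpha^\vee\rangle$, or $\infty$ if these all vanish. For $\beta\in\Phi^+$ put $q_\beta=\min_{\alpha\in\operatorname{supp}\beta}q_\alpha$. Let $R=\prod_{q_\beta<\infty}U_{-\beta}$, a normal subgroup of $U^-$, and let $N=\dim R$.

The stabilizer of the lines $kv^\lambda$ contains $B$ and meets $U_{-\alpha}$ in $U_{-\alpha}[q_\alpha]$. By Wenzel's theorem [We], it equals $\bigcap_\alpha G[q_\alpha]P^\alpha$, where $P^\alpha\supset B$ is the reduced maximal parabolic subgroup. It meets $U^-$ in $\prod_\beta U_{-\beta}[q_\beta]$. Hence the tangent space $M=T_v(Gv)\subset V$ is
$$M=V_0\oplus\bigoplus_{q_\beta<\infty}km_\beta,\qquad 0\ne m_\beta\in V_{q_\beta\beta}.$$
Here $m_\beta=e_{-\beta}v$ if $q_\beta=1$, while $e_{-\beta}v=0$ if $q_\beta>1$.

Let $P=\bigcap_{q_\alpha=1}P^\alpha$. The differential of $Gv\to G/P$ gives an exact sequence of graded $U$-modules
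$$0\to M'\to M\to\mathfrak g/\mathfrak p\to0,\qquad M'=V_0\oplus\bigoplus_{1<q_\beta<\infty}km_\beta.\tag{3.1}$$

Choose linear forms $y_\beta$ on $V$, factoring through $V_{q_\beta\beta}$, with $y_\beta(m_\beta)=1$. They define a map $y:V\to\mathbb A^N$ with $M\cap\ker y=V_0$.

**Lemma 3.1.** *The map $y:U^-v\to\mathbb A^N$ is an isomorphism. For any point $z$ of $V^\natural$ over any extension field, the map $R\to\mathbb A^N$, $u\mapsto y(uz)$, is finite and surjective of degree $\prod_{q_\beta<\infty} q_\beta$.*

*Proof.* The algebra $k[U^-v]$ has dimension $N$ and is positively graded by height. The $y_\beta$ span its cotangent space at $v$, so they generate it freely.

The map $R\to U^-v$ is bijective. Hence the functions $y_\beta(uv)$ form a homogeneous system of parameters in $k[R]$, of degrees $q_\beta\operatorname{ht}\beta$. So $k[R]$ is free of rank $\prod q_\beta$ over the algebra they generate. The same holds for the $y_\beta(uz)$, since $y_\beta(uz)-y_\beta(uv)$ has lower degree. ∎

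Put $Y(z)=y(z^\natural)$ and $\Psi=(\tau,Y):V^\circ\to A\times\mathbb A^N$.

**Definition.** A vector $x\in V^\natural$ is *admissible* if $y(x)=0$ and $\Psi$ maps $Gx\cap V^\circ$ isomorphically onto $A\times\mathbb A^N$.

The vector $v$ is admissible. If $x$ is admissible, then so is $t*x$, and the two orbits are isomorphic.

**Proposition 3.2.** *Let $x$ be admissible and $X=Gx$.*

*(a) $X$ is spherical, with $X_0=X\cap V^\circ$ and weight lattice $\Xi$.*

*(b) Every invariant valuation satisfies $\nu\big(\sum c_{\chi,I}f_\chi Y^I\big)=\min\{\nu(\chi):c_{\chi,I}\ne0\}$.*

*(c) The depths of $x$ lie in $\Xi$ and generate the cone $\mathcal C$.*

*(d) For each face $F$ of $\mathcal C$, the vector $x_F=\sum_{\gamma\in F}x_\gamma$ is admissible. The datum $I(Gx_F)$ is obtained from $I(X)$ by discarding the spherical roots outside $F$. If $\ell\ge0$ on $\mathcal C$, the varieties $Gx(t)\cap V^\circ$ are the fibres of a closed subscheme of $\mathbb A^1\times V^\circ$ that is smooth over $\mathbb A^1$.*

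*(e) If $x'$ is admissible and the reduced stabilizers of $x$ and $x'$ are conjugate, then $x'\in T*x$.*

*Proof.* (a) By Lemma 3.1, the fibres of $\tau$ on $X\cap V^\circ$ are $U^-$-orbits. The torus $T$ permutes them transitively.

(b) For a linear form $\varphi$ on $\nabla(\lambda)$ we have $\nu(\varphi/\tau_\lambda)\ge0$, because $\varphi$ is a combination of translates of $\tau_\lambda$. The residues of these functions define a point $\xi$ of $V^\natural$ over the residue field of $\nu$.

Let $Q=\sum a_IY^I$ with $a_I\in k(A)$ and $\min\nu(a_I)=0$, and let $\bar Q\ne0$ be the residual polynomial. If $\nu(Q)>0$, then $\bar Q(y(\xi))=0$. The coefficients are $U^-$-invariant, so $\bar Q(y(u\xi))=0$ for all $u\in R(k)$. This contradicts Lemma 3.1. Hence $\nu(\sum a_IY^I)=\min\nu(a_I)$ in general. On $k[A]$ the valuation is $T$-invariant, so it is monomial.

(c) By (b), for $\varphi$ as above,
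$$\varphi/\tau_\lambda=\sum_{\chi\in\Xi\cap\mathcal C}\ \sum_I c_{\chi,I}\,f_{-\chi}Y^I\quad\text{on }X_0.\tag{3.2}$$
Evaluating on $Tx$, where $Y=0$, shows that the depths of $x$ lie in $\Xi\cap\mathcal C$.

Conversely, let $\ell$ be nonnegative on the depths. Then $f\mapsto\operatorname{ord}_{t=0}f(g\ell(t)^{-1}x)$, with $g$ generic, is an invariant valuation. Its value on $\tau_\lambda$ is $-\ell(\lambda)$. So $\ell\geq 0$ on $\mathcal C$.

(d) Let $\ell\ge0$ on $\mathcal C$ and $F=\mathcal C\cap\ell^\perp$. The equations (3.2) present $X_0$ as a graph over $A\times\mathbb A^N$. Replacing $f_{-\chi}$ by $t^{\ell(\chi)}f_{-\chi}$ gives a graph $\mathcal Y$ over $\mathbb A^1\times A\times\mathbb A^N$. Its fibre at $t\ne0$ is $Gx(t)\cap V^\circ$.

Since $\mathcal Y$ is closed, its fibre at $0$ contains $Gx_F\cap V^\circ$. This set surjects onto $A\times\mathbb A^N$ by Lemma 3.1, so it is the whole fibre. Thus $x_F$ is admissible.

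By (a) and (c), $Gx_F$ has lattice $\Xi$ and cone $F$. For both $X$ and $Gx_F$, the set $S^p$ is $\{\alpha:q_\alpha=\infty\}$. Finally, $\delta_D^\alpha(\lambda)$ is the order of $x^\lambda|_{\mathbb P_\alpha}$ at the point belonging to $D$. This restriction depends only on the components of depth in $\mathbb N\alpha$, so it is unchanged if $\alpha\in F$.

(e) Choose $g$ such that $gx$ and $x'$ have the same reduced stabilizer. A spherical subgroup fixes at most a line of vectors in $\nabla(\lambda)$, so $gx$ and $x'$ are componentwise proportional. By (a), $gx=utx$ with $u\in U^-$ and $t\in T$. Hence $x'=u(t*x)$. Since $y$ is injective on $U^-(t*x)$, we get $x'=t*x$. ∎

### 3.2. The generic stabilizer

**Proposition 3.3.** *A principal space $X$ with basis $\Lambda$ is isomorphic to $Gx$ for an admissible $x\in V$.*

*Proof.* Here $q_\alpha$ is the minimum of the exponents $q_{D,\alpha}$. Let $x$ be the tuple of pullbacks to $G$ of the $f_\lambda$, for $\lambda\in\Lambda$. It defines an equivariant map $\phi:X\to V$ with $\phi^{-1}(V^\circ)=X_0$.

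Let $B_H,U_H,R_H$ be the intersections of $H$ with $B^-,U^-,R$. The image of $B_H$ in $T$ is $T_0=\bigcap_{\chi\in\Xi}\ker\chi$.

*Step 1. The image $\bar H$ of $H\cap P_\alpha$ in $\operatorname{Aut}\mathbb P_\alpha=\mathrm{PGL}_2$ contains $\mathrm{PGL}_2[q]$, where $q=q_\alpha$.*

This is clear in type $(p)$. In the other types, each color moved by $\alpha$ meets $P_\alpha/(H\cap P_\alpha)$ in a single reduced $B^-$-orbit. So its divisor on $\mathbb P_\alpha$ is a minimal nonempty $\bar H$-stable closed subscheme, that is, a schematic $\bar H$-orbit. It suffices to show that $\bar H$ contains $U'_+[q]$ and $U'_-[q]$ for two opposite root groups $U'_\pm$ of a maximal torus $T'$.

In types $(a)$ and $(2a)$, take $T'\subset\bar H$. Then $\bar H^0=U'_-[q']\,T'\,U'_+[q'']$ for some $q',q''$. Its orbits through the two fixed points of $T'$ have lengths $q'$ and $q''$. Hence $q',q''\ge q$.

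In type $(b)$, take $U'_+\subset\bar H$. The orbit of its fixed point has length $q$. So $\bar H$ contains the subgroup $L$ generated by the conjugates $u_-(s)U'_+u_-(s)^{-1}$ with $s^q=0$. The torus $T'$ normalizes $L$. Therefore $LT'=U'_-[q']\,T'U'_+$ for some $q'$, and $U'_-[q']\subset L$. The lower left entry of $u_-(s)u_+(1)u_-(s)^{-1}$ is $-s^2$, so $s^{2q'}=0$ in $k[s]/(s^q)$. As $p>2$, this gives $q'\ge q$.

*Step 2. The image of $U_H$ in $U^-/[U^-,U^-]=\prod_{\alpha\in S}U_{-\alpha}$ is $\prod_\alpha U_{-\alpha}[q_\alpha]$.*

By Step 1, the image of $B_H$ in $\operatorname{Aut}\mathbb P_\alpha$ contains $\mathbb G_m[q_\alpha]\ltimes U_{-\alpha}[q_\alpha]$. Taking commutators, the image of $U_H$ in $U_{-\alpha}$ contains $U_{-\alpha}[q_\alpha]$.

This image is no larger. Indeed, it acts by translations on the complement of the base point in $\mathbb P_\alpha$, and it preserves a divisor consisting of one or two points of multiplicity $q_\alpha$.

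Let $s_\alpha$ be the coordinate on $U_{-\alpha}$. It remains to show that the additive characters $s_\alpha^{p^i}$ with $p^i<q_\alpha$ are linearly independent on $U_H$. Each is nonzero there, and the image of $U_H$ is $T_0$-stable. So it suffices to check that their $T_0$-weights are distinct.

Suppose that $p^i\alpha-p^j\alpha'\in\Xi$, with $p^i<q_\alpha$, $p^j<q_{\alpha'}$ and $i\le j$. Pairing with $\alpha^\vee$ gives $i=j$ and $\langle\alpha',\alpha^\vee\rangle\equiv2\pmod p$. By symmetry, $\langle\alpha,\alpha'^\vee\rangle\equiv2$. If $\alpha\ne\alpha'$, one of these two integers is $0$ or $-1$, which is impossible.

*Step 3. We have $U^-=RU_H$, and $u\mapsto y(ux)$ induces an isomorphism $R/R_H\to\mathbb A^N$.*

The map $U_H\to U^-/R$ is onto, because it is onto the abelianization. Consider the cokernel of $R_H\to\prod_{q_\alpha<\infty}U_{-\alpha}[q_\alpha]$. It is an infinitesimal quotient of the smooth group $U_H/R_H\cong U^-/R$, so it is trivial.

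Filter $U^-$ by height. We have $[R_H,U_H]\subset R_H$. If $\beta=\beta'+\eta$, the graded commutator $U_{-\beta'}\times U_{-\eta}\to U_{-\beta}$ is a nonzero multiple of multiplication, and $q_\beta=\min(q_{\beta'},q_\eta)$. By (∗) and induction, $\operatorname{gr}R_H$ contains $U_{-\beta}[q_\beta]$ whenever $q_\beta<\infty$.

On the other hand, the composite $R\to R/R_H\to\mathbb A^N$ is finite of degree $\prod q_\beta$ by Lemma 3.1. So $R_H$ is finite of exactly this order, and the second map is finite and birational. It is therefore an isomorphism.

*Conclusion.* The fibres of $X_0\to A=T/T_0$ are translates of $U^-/U_H=R/R_H$. By Step 3, $\Psi\phi:X_0\to A\times\mathbb A^N$ is an isomorphism on all fibres over $A$, so it is an isomorphism. Hence $X\cong Gx$. Moving the base point by an element of $R$ achieves $y(x)=0$. ∎

**Remark 3.4.** If $\alpha$ has type $(a)$ and both its exponents are $1$, then $\alpha\in\Xi$. Indeed, $x^{\lambda_D}(u_\alpha(s))$ and $x^{\lambda_{D'}}(u_\alpha(s))$ are distinct polynomials of degree $\le1$ with constant term $1$. So $\alpha$ is a depth of $x$. In the same way, $2\alpha\in\Xi$ if $\alpha$ has type $(2a)$ and exponent $1$.

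### 3.3. Proof of Theorem B

Apply Proposition 3.3 to $\hat X$. The $Y_\beta$ are $\mathbb T$-invariant, so $k[X_0]=k[\Xi][Y]$. Invariant valuations extend from $X$ to $\hat X$ [K3, §1], so the formula in 3.2(b) holds on $X$.

Suppose that $\overline X$ is simple, with cone $\mathcal D$. The complement of the colors is normal and affine, and it meets every orbit [K3, §2]. Its regular functions are the elements of $k[X_0]$ with nonnegative order along all $G$-stable divisors. By 3.2(b), they form the ring $k[\mathcal D^\vee\cap\Xi][Y]$. For general $\overline X$ these identifications glue to give $Z\times\mathbb A^N$.

The $G$-translates of this chart cover $\overline X$. Orbit closures are intersections of $G$-stable divisors, so they meet the chart in products of toric orbit closures with $\mathbb A^N$. Hence they are normal and Cohen–Macaulay.

Finally, every spherical variety is the image of a toroidal one under a proper birational equivariant morphism [K3]. A regular subdivision of the fan gives a resolution. ∎

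## 4. Rigidity

Call $w\in V$ *invariant modulo $M$* if $uw-w\in M$ for all $u\in U$. The components $w_\gamma$ then have the same property.

In the next lemma, $\mathcal O$ is $k[[t]]$ or the ring of integers of a finite extension of $\operatorname{Frac}W(k)$. We use the standard $\mathbb Z$-forms of $G$ and $V$.

**Lemma 4.1.** *Let $z_1,z_2\in V^\natural(\mathcal O)$ reduce to $v$. Assume that the orbit of $z_1$ in the generic fibre has the same dimension as $Gv$. Assume also that some closed subscheme $\mathcal Y\subset V^\circ_{\mathcal O}$ has generic fibre $Gz_2\cap V^\circ$ and special fibre the variety $B^-v$. If $z_1-z_2=\pi\tilde w$, with $\pi\neq0$ a nonunit and $\tilde w\in V(\mathcal O)$, then the reduction $w$ of $\tilde w$ is invariant modulo $M$.*

*Proof.* Take the closure in $G_{\mathcal O}$ of the generic stabilizer of $z_1$. It is flat. Its special fibre is a subgroup of full dimension in the stabilizer of $v$, so it contains $U$.

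After a finite extension of $\mathcal O$, any $u\in U(k)$ therefore lifts to an element $g\in G(\mathcal O)$ that fixes $z_1$. Then $z_2$ and $gz_2$ are points of $\mathcal Y$, and
$$z_2-gz_2=\pi(g\tilde w-\tilde w).$$
Expanding the equations of $\mathcal Y$ to first order shows that $uw-w$ is tangent to its special fibre at $v$. ∎

We need three facts about the $T$-weights of rational cohomology.

**Lemma 4.2.** *(a) The weights of $H^1(U,k)$ are the $-p^i\alpha$, with $\alpha\in S$ and $i\ge0$.*

*(b) If $-\kappa$ is a weight of $H^2(U,k)$, then $\kappa$ is $p^i\alpha$, or $p^i\alpha+p^j\alpha'$ with $i>j$, or $p^i(\alpha+s_\alpha\alpha')$ with $\alpha\ne\alpha'$. Here $\alpha,\alpha'\in S$, $i,j\ge0$, and $s_\alpha$ is the reflection.*

*(c) If $\gamma\in\mathbb NS$ and $|\operatorname{supp}\gamma|\ge2$, then $H^1(U,\mathfrak g)_{-\gamma}=0$.*

*Proof.* Part (a) holds because $H^1(U,k)=\operatorname{Hom}(U,\mathbb G_a)$. Part (b) is [BNP, Theorem 5.8], together with the Künneth formula.

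For (c), it suffices to treat a simple module $L(\mu)$ with $\mu$ dominant in $\mathbb ZS$. Note that $\mu\in\mathbb NS$. Restriction to $U$ gives inclusions $L(\mu)\subset\nabla(\mu)\subset k[U]$, where the constants have weight $\mu$. Since $k[U]$ is injective, $H^1(U,L(\mu))=(k[U]/L(\mu))^U$.

The invariants of $\nabla(\mu)/L(\mu)$ have dominant weights, and $-\gamma$ is not dominant.

A function $f\in k[U]$ lies in $\nabla(\mu)$ iff, for each $\alpha\in S$, the polynomial $f(u_\alpha(s)u)$ has degree at most $\langle\mu,\alpha^\vee\rangle$ in $s$. This condition expresses regularity along the divisors outside the big cell. So the higher coefficients embed $k[U]/\nabla(\mu)$ into a sum of copies of $k[U]$, whose invariants have weights $\mu-j\alpha$. The equation $\gamma+\mu=j\alpha$ is impossible. ∎

**Setting for the rest of this section.** Let $X$ be a principal space, either over $k$ or over an algebraically closed field of characteristic $0$. Form $V,v,M$ over $k$ from its basis $\Lambda$. Let $0\ne\gamma\in\Xi\cap\mathcal C$ lie on no extremal ray of $\mathcal C$, and put $J=\operatorname{supp}\gamma$. Assume one of the following.

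- **(U)** $X$ is untwisted.
- **(R)** $X$ has reduced stabilizer, and $\gamma$ lies in the relative interior of $\mathcal C$.

In both cases,
$$\text{every color moved by a root of $J$ has exponent $1$ for some root of $J$.}\tag{4.1}$$
In case (R) this follows from Lemma 2.1. Indeed, $J$ is the union of the supports of all spherical roots, so by (F1) and (F2) it contains every root that shares a color with another root.

**Proposition 4.3.** *If some $w\in V_\gamma\setminus M$ is invariant modulo $M$, then $\gamma$ is the sum of two adjacent simple roots of type $(a)$.*

*Proof.* Put $J_1=\{\alpha\in J:q_\alpha=1\}$.

*Step 1. The vectors $h_\alpha v$, for $\alpha\in J_1$, span at least a plane.*

The $\lambda_D$-component of $h_\alpha v$ is nonzero iff $\alpha$ moves $D$ with exponent $1$. If the span were at most a line, then by (4.1) a single root would move all the colors moved by $J$. By (F2) and (F3), all $\alpha^r$ with $\alpha\in J$ would then be proportional. But these coroots separate the points of $\mathbb QJ$, and $\mathbb QJ$ contains the smallest face of $\mathcal C$ through $\gamma$, which has dimension at least $2$.

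In particular $|J_1|\ge2$. The depths of $M'$ have support disjoint from $J_1$. Hence
$$\gamma-n\eta\text{ is not a depth of $M'$, for any $\eta\in S$ and $n\ge0$.}\tag{4.2}$$

*Step 2. $J_1$ has exactly two elements.*

Give $V_\gamma$ the weight $-\gamma$. Since $V^U=V_0$, the cocycle $u\mapsto uw-w$ has nonzero class in $H^1(U,M)_{-\gamma}$. By (4.2) and Lemma 4.2(a), $H^1(U,M')_{-\gamma}=0$. So (3.1) gives $H^1(U,\mathfrak g/\mathfrak p)_{-\gamma}\ne0$. Lemma 4.2(c) then gives $H^2(U,\mathfrak p)_{-\gamma}\ne0$.

Therefore $\kappa=\gamma+\mu$ for some weight $\mu$ of $\mathfrak p$ and some $\kappa$ as in Lemma 4.2(b). The coefficients of $\mu$ on $J_1$ are nonnegative. Hence $J_1=\operatorname{supp}\kappa=\{\alpha,\alpha'\}$, and on $J_1$ the coefficients of $\gamma$ are at most those of $\kappa$.

*Step 3. We have $e_\eta w\ne0$ for some $\eta\in S$.*

Otherwise $\operatorname{Lie}U$ kills $w$, and the cocycle takes values in $M^{\operatorname{Lie}U}$. If $q_\beta=1$, then $e_{-\beta}v$ is not killed by $\operatorname{Lie}U$. For simple $\beta$ this holds because $h_\beta v\neq 0$, and otherwise it follows from (∗). So $M^{\operatorname{Lie}U}\subset M'$, and the class of the cocycle is zero, a contradiction. The same argument applies to $w+m$ for any $m\in M\cap V_\gamma$.

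By (4.2), $e_\eta w\ne0$ forces $\gamma-\eta$ to be a root. So $\kappa$ is a sum of at most three roots, all supported in $J$.

Suppose that $J$ has no component of type $G_2$. Then $\kappa$ pairs to at most $6$ with $\alpha^\vee$ and $\alpha'^\vee$. Since $p\ge5$, Lemma 4.2(b) leaves only $\kappa=\alpha+s_\alpha\alpha'$, up to exchanging the two roots. In this case,
$$\text{the coefficients of $\gamma$ at $\alpha,\alpha'$ are at most $3$, and one of them is $1$.}\tag{4.3}$$

*Step 4. $\gamma$ is a root, and $\{\eta\in S:\gamma-\eta\in\Phi\}=\{\alpha,\alpha'\}$.*

Let $\eta\in S$ be such that $\beta=\gamma-\eta$ is a root. Then $q_\beta=1$. We can write $e_\eta w=c_\eta e_{-\beta}v$ and $e_\beta w=c'_\eta e_{-\eta}v$, so
$$[e_\eta,e_\beta]w=c'_\eta h_\eta v-c_\eta h_\beta v.\tag{4.4}$$

We have $h_\beta v=a\,h_\alpha v+a'h_{\alpha'}v$, where $a,a'$ are the coefficients of $\alpha^\vee,\alpha'^\vee$ in $\beta^\vee$. They are smaller than $5$. This is automatic outside type $E_8$, and follows from (4.3) in that type.

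By symmetry we may assume $\eta\ne\alpha'$. Then $a'\ne0$ and $h_\eta v\in kh_\alpha v$. By Step 1, $h_\beta v\notin kh_\eta v$. So $[e_\eta,e_\beta]w=0$ implies $c_\eta=0$. Step 3 now shows that $\gamma$ is a root and that $e_\gamma w\ne0$.

For any one $\eta$ as above, we can arrange $c_\eta=0$ by subtracting a multiple of $e_{-\gamma}v$ from $w$. By Step 3 there must therefore be at least two such $\eta$. If one of them lay outside $J_1$, we would have $h_\eta v=0$. After the subtraction, (4.4) would give $e_\gamma w=0$, which we have just excluded. This proves the claim.

*Step 5. The possible roots $\gamma$.*

For $\eta\in J\setminus J_1$, the integer $\langle\gamma,\eta^\vee\rangle$ is divisible by $p$, because $\gamma\in\Xi$. Hence
$$\gamma\perp J\setminus J_1.\tag{4.5}$$
The diagram $J$ is connected. Outside type $G_2$, the condition $\gamma-\alpha\in\Phi$ implies $\langle\gamma,\alpha^\vee\rangle\ge0$, and likewise for $\alpha'$. So $\gamma$ is then the highest root or the highest short root of $J$.

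Step 4 leaves the cases listed below, and the highest short root of $F_4$ with $J_1=\{\alpha_3,\alpha_4\}$. The latter has coefficients $3,2$ on $J_1$, contrary to (4.3).

- $A_n$ or $B_n$, $n\ge2$: $\ \gamma=\alpha_1+\dots+\alpha_n$ and $J_1=\{\alpha_1,\alpha_n\}$.
- $C_n$, $n\ge3$: $\ \gamma=\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$ and $J_1=\{\alpha_1,\alpha_2\}$.
- $G_2$: $\ \gamma=\alpha_1+\alpha_2$.

*Step 6. $J\setminus J_1\subset S^p$.*

This is clear in case (U). Assume (R), and let $\eta\in J\setminus J_1$ lie outside $S^p$. Then $J$ has type $A$, $B$ or $C$. By (4.1), each color moved by $\eta$ is moved by $\alpha$ or $\alpha'$ with exponent $1$. So $\eta$ has type $(b)$ or $(a)$.

*Type $(b)$.* Say $\eta$ shares its color with $\alpha$. Then $\eta^r=q\alpha^r$ with $q\ge5$, and $\sigma_0=\alpha+q\eta\in\Sigma$. By (4.5), $\gamma$ is orthogonal to $\eta$, hence also to $\alpha$ and to $\sigma_0$.

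Since $\gamma$ is a positive combination of all spherical roots, some $\sigma\in\Sigma$ has negative scalar product with $\sigma_0$. Then $\langle\sigma,\eta^\vee\rangle=q\langle\sigma,\alpha^\vee\rangle\le-5$. By the table in (F4), $\sigma=\alpha''+q'\eta'$ has support $A_1\times A_1$, with $q'>1$.

By (4.1) and (F2), we have $\alpha''=\alpha'$ and $\eta'\in J\setminus J_1$. As before, $\gamma\perp\alpha'$. So $\gamma\perp J$, which is absurd.

*Type $(a)$.* Let $\eta$ move $D$ and $D'$, with exponents $d,d'\ge5$. By (F3) we may assume that $\alpha$ moves $D$ but not $D'$, and that $\alpha'$ moves $D'$ but not $D$, each with exponent $1$. The relation $d\delta_D+d'\delta_{D'}=\eta^r$ gives
$$\delta_{D'}(\alpha)=\frac{\langle\alpha,\eta^\vee\rangle-d}{d'},\qquad\delta_D(\alpha')=\frac{\langle\alpha',\eta^\vee\rangle-d'}{d}.\tag{4.6}$$
Both numbers are negative.

Suppose first that $\alpha$ and $\alpha'$ move no common color. By (F3) they are adjacent, so $J$ has type $C_n$, and both numbers in (4.6) are at least $-1$. Clearing denominators and adding the two inequalities shows that $\eta$ is orthogonal to $\alpha$ and $\alpha'$.

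However, $\alpha_3$ is not orthogonal to $\alpha_2\in\Sigma$, so $\alpha_3\notin S^p$. As type $(b)$ has been excluded, we could have taken $\eta=\alpha_3$. This is a contradiction.

Suppose now that $\alpha$ and $\alpha'$ move a common color $D_0$, with exponents $c,c'$. Evaluating $\alpha^r=\delta_D+c\delta_{D_0}$ and $\alpha'^r=\delta_{D'}+c'\delta_{D_0}$ on $\eta$ gives
$$\frac{\langle\eta,\alpha^\vee\rangle-1/d}{c}=\frac{\langle\eta,\alpha'^\vee\rangle-1/d'}{c'}.$$
Comparing $p$-adic valuations, we get $cd=c'd'$. Therefore
$$\langle\alpha,\alpha'^\vee\rangle=\delta_{D'}(\alpha)+c'/c=\langle\alpha,\eta^\vee\rangle/d'.$$
Since $d'\ge5$, the root $\alpha$ is orthogonal to $\alpha'$ and $\eta$.

By (4.1), $J$ moves only the colors $D,D',D_0$. So $J\setminus S^p=\{\alpha,\alpha',\eta\}$ by (F2) and (F3). As $\alpha\in\Sigma$ is also orthogonal to $S^p$, it is isolated in $J$. This is again a contradiction.

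*Step 7. Conclusion.*

The set $J$ is a union of supports of spherical roots. Suppose $|J|\ge3$. Choose $\sigma\in\Sigma$ with support in $J$, such that the support contains $\alpha_1$ in types $A_n,B_n$ and $\alpha_n$ in type $C_n$. Since $\sigma\perp S^p$ and $J\setminus S^p=J_1$, the table in (F4) forces $\sigma=\gamma$. But $\gamma$ lies on no extremal ray.

So $J=\{\alpha,\alpha'\}$ and $\gamma=\alpha+\alpha'$. There are two spherical roots in $\mathbb QJ$, and neither is proportional to $\gamma$. By (F4) and (F1), each of $\alpha,\alpha'$ has type $(a)$ or $(2a)$.

One of the two coroots takes the value $1$ on $\gamma$, so the corresponding root has type $(a)$. The other root then lies in $\Xi_p$, so it too has type $(a)$. ∎

The remaining case needs one more constraint.

**Lemma 4.4.** *Suppose $\gamma=\alpha+\alpha'$ with $\alpha,\alpha'$ adjacent and of type $(a)$, and let $F$ be the face they span. There are colors $D,D'$ such that the projection $\operatorname{pr}:V\to\nabla(\lambda_D)\oplus\nabla(\lambda_{D'})$ has the following properties.*

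*(a) $\operatorname{pr}(x_F)\in U^-\operatorname{pr}(v)$ for every admissible $x$ such that $Gx$ has the system of $X$.*

*(b) If $w\in V_\gamma$ is invariant modulo $M$ and $\operatorname{pr}(w)$ is tangent to $U^-\operatorname{pr}(v)$ at $\operatorname{pr}(v)$, then $w\in M$.*

*Proof.* We first choose colors $E,E'$, moved by $\alpha,\alpha'$ respectively, such that $0$ is the only point of $F$ where $\delta_E$ and $\delta_{E'}$ are both $\le0$.

If there is a common color, take it for both. Otherwise all four exponents are $1$ by (4.1), and $\alpha,\alpha'\in\Xi$ by Remark 3.4. Say $\langle\alpha,\alpha'^\vee\rangle=-1$. By (F3), the two colors of $\alpha'$ take the values $0$ and $-1$ on $\alpha$. Let $E'$ be the first of them, and let $E$ be either color of $\alpha$.

Let $D,D'$ be the other colors of $\alpha,\alpha'$. By (4.1), $\langle\lambda_D,\alpha^\vee\rangle=\langle\lambda_{D'},\alpha'^\vee\rangle=1$.

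(a) Consider the $G$-module of functions on $Gx_F$ given by polynomials of bidegree $(m,m')$ in the two components. A nonzero $B^-$-semi-invariant in it does not vanish at $x_F$. So its weight is $m\lambda_D+m'\lambda_{D'}-\gamma'$ with $\gamma'\in F$. Its regularity and 3.2(d) give $\delta_E(\gamma')\le0$ and $\delta_{E'}(\gamma')\le0$. Hence $\gamma'=0$.

Every nonzero submodule therefore contains $\tau_{\lambda_D}^m\tau_{\lambda_{D'}}^{m'}$. This polynomial is nonzero at $v$, which is a limit of the vectors $t*x_F$. It follows that the bihomogeneous polynomials vanishing on $G\operatorname{pr}(v)$ restrict to zero on $Gx_F$. So the pair of lines defined by $\operatorname{pr}(x_F)$ lies in the closed orbit of the pair defined by $\operatorname{pr}(v)$. As $x_F\in V^\natural$, this proves (a).

(b) By §3.1, applied to $\{\lambda_D,\lambda_{D'}\}$, the vector $\operatorname{pr}(w)$ is a multiple of $e_{-\gamma}\operatorname{pr}(v)$. So we may assume $\operatorname{pr}(w)=0$. Now $e_\alpha w$ is a multiple of $e_{-\alpha'}v$, whose $\lambda_{D'}$-component is nonzero. Hence $e_\alpha w=0$, and likewise $e_{\alpha'}w=0$. As $w$ has depth $\alpha+\alpha'$, it is fixed by $U$. So $w=0$. ∎

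## 5. Uniqueness

Let $K(X)\subset G(k)$ be the group of elements that stabilize, by right translation, the preimage in $G$ of each color. Let $\Gamma(X)$ be the image of $K(X)\cap B^-$ in $T(k)$. It depends only on the conjugacy class of $H_{\rm red}$. Passing to the principal cover multiplies both groups by $\mathbb T$.

**Lemma 5.1.** *Let $x$ be admissible with $Gx$ principal with basis $\Lambda$, and let $F$ be a face of $\mathcal C$. Then $K(Gx_F)$ is the stabilizer of the lines $kx_F^\lambda$, and $\Gamma(Gx_F)=\{t:t*x_F=x_F\}$.*

*Proof.* The group $K(Gx_F)$ preserves the divisor of each $x_F^\lambda$, hence its line. Conversely, an element that preserves the lines induces an automorphism of $Gx_F$ by rescaling the components. This automorphism fixes every color, because the two colors of a root of type $(a)$ have different functionals by 3.2(d).

An element $ut\in B^-$ preserves the lines iff $u(t*x_F)=x_F$. By admissibility, this implies $t*x_F=x_F$. Conversely, if $t*x_F=x_F$, then $t$ preserves the lines. ∎

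**Lemma 5.2.** *If $\Sigma=\{\sigma\}$, then $(\sigma,S^p)$ determines the preimages of the colors in $G$ up to a simultaneous right translation. If $\sigma$ is a simple root, its two colors may be matched in either order.*

*Proof.* Put $K=K(X)$. To study $G/K$ we may assume that $X=Gx$ is principal. The depths of $x$ are multiples of $\sigma$, so $K\supset(\ker\sigma)^0$ by Lemma 5.1. Hence the weight lattice of $G/K$ lies in $\mathbb Q\sigma$.

If this lattice were zero, $G/K$ would be complete. The orbit of the lines $kx^\lambda$ would then contain the lines $kv^\lambda$, forcing $x=v$, contrary to 3.2(c).

So $G/K$ has rank one. Its valuation cone is the image of that of $X$, and its open orbit has the same preimage in $G$. By (F4), $(\sigma,S^p)$ determines $K^0$ up to conjugacy. It therefore determines the components of $G\setminus B^-K^0$ up to right translation.

For $\alpha$ of type $(b)$ or $(2a)$, the preimage of its color is the union of the components that are not $P_\alpha$-stable. If $\sigma=\alpha$, there are two such components. Then $K^0$ is induced from a maximal torus of $\mathrm{PGL}_2$, and its normalizer exchanges these two components and fixes the other colors. ∎

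In particular, if $\Sigma=\{\sigma\}$, the group $\Gamma(X)=\Gamma(\sigma,S^p)$ depends only on $(\sigma,S^p)$.

**Theorem 5.3.** *(a) $I(X)$ determines $H_{\rm red}$ up to conjugacy.*

*(b) $\Gamma(X)=\bigcap_{\sigma\in\Sigma}\Gamma(\sigma,S^p)$.*

*Proof.* We use induction on $r=|\Sigma|$, for all $G$ at once. By Lemma 2.1 and §2.3, it suffices to consider principal spaces $X_1,X_2$ with reduced stabilizers and the same system. Write $X_i=Gx_i$, with $x_1,x_2$ admissible in the same module $V$.

If $r=0$, then $x_1=x_2=v$, and both statements follow.

If $r=1$, then (b) is a definition. The function $x_i^\lambda$ is determined up to a scalar by its weight and its divisor, which is reduced. So (a) follows from Lemma 5.2.

Let $r\ge2$.

**Claim.** *If $x_{1,\rho}=x_{2,\rho}$ for every extremal ray $\rho$ of $\mathcal C$, then $x_1=x_2$.*

Let $F$ be a proper face. By 3.2(d), the induction hypothesis (a) and 3.2(e), we have $x_{2,F}=t*x_{1,F}$ for some $t\in T$. This $t$ fixes $x_{1,\rho}$ for every extremal ray $\rho\subset F$. By Lemma 5.1 and the induction hypothesis (b), it fixes $x_{1,F}$. So $x_1$ and $x_2$ agree on all proper faces.

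Suppose $x_1\ne x_2$. Choose a cocharacter $\ell$ that is positive on $S$ and separates the depths occurring in $V$. Let $\gamma$ be the depth of $x_1-x_2$ with the smallest value of $\ell$, and put $w=(x_1-x_2)_\gamma$.

Then $\gamma\in\Xi$ lies in the relative interior of $\mathcal C$. Also $w\notin M$, because $y(w)=0$. Apply Lemma 4.1 to $x_1(t)$ and $x_2(t)$, using the family in 3.2(d). It shows that $w$ is invariant modulo $M$.

By Proposition 4.3, we are in the situation of Lemma 4.4, with $F=\mathcal C$. The curves $\operatorname{pr}(x_1(t))$ and $\operatorname{pr}(x_2(t))$ both lie in $U^-\operatorname{pr}(v)$, so $\operatorname{pr}(w)$ is tangent to this variety. Hence $w\in M$. This contradiction proves the claim.

For (a), the case $r=1$ gives $x_{2,\rho}=t_\rho*x_{1,\rho}$ for each extremal ray $\rho$. The rays are linearly independent, so some $t\in T$ agrees with $t_\rho$ on $\rho\cap\mathbb ZS$ for every $\rho$. The claim gives $x_2=t*x_1$.

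For (b), apply the claim to $x_1$ and $t*x_1$, and use Lemma 5.1. ∎

**Proof of Theorem A.** By §2.3 we may assume that both spaces are principal. By Proposition 3.3 they are the orbits of admissible vectors $x_1,x_2$ in the same $V$. Their reduced stabilizers are conjugate by Theorem 5.3(a). So $x_2\in T*x_1$ by 3.2(e), and $Gx_1\cong Gx_2$. ∎

**Corollary 5.4.** *Give $G$ its split $\mathbb F_p$-structure. Every spherical subgroup is conjugate to one defined over $\mathbb F_p$.*

*Proof.* The Frobenius automorphism of $k$ preserves systems, so it carries $H$ to a conjugate of $H$. By Lang's theorem it fixes some conjugate of $H$. ∎

## 6. Proof of Theorem C

Uniqueness follows from Theorem A. It remains to show that the same invariants occur on both sides.

### 6.1. An untwisted system is a Luna datum

Let $X$ be untwisted. We first show that $\Sigma\subset\Xi$. We may assume that $X=Gx$ is principal. By Remark 3.4, we need only consider $\sigma$ with $|\operatorname{supp}\sigma|\ge2$.

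Let $\rho$ be the ray of $\sigma$, and let $\gamma=n\sigma\in\Xi$ be the smallest nonzero depth of $x_\rho$. Lemma 4.1, applied to $x_\rho(t)$ and $v$, shows that $w=x_\gamma\notin M$ is invariant modulo $M$.

Here $M'=V_0$, so (4.2) holds. The first part of Step 3 in Proposition 4.3 then shows that $\gamma$ is a sum of two roots. A nonzero sum of two roots does not lie in $p\mathbb ZS$. So $p\nmid n$, and since $\sigma\in\Xi_p$, we get $\sigma\in\Xi$.

Luna normalizes spherical roots to be primitive in $\Xi$. Pairing the entries of (F4) with simple coroots and colors shows that this normalization is $\sigma$ or $\sigma/2$. The second can occur only for the $A_1\times A_1$ root, the $D_n$ root and the root $\alpha_1+2\alpha_2+3\alpha_3$. These halves are in Luna's list.

With all exponents equal to $1$, and $\Sigma\subset\Xi$, the properties A1–A8 proved in [K1, §7] are now Luna's axioms [Lu, §2]. By [BP, CF], the invariants of $X$ are those of a complex spherical homogeneous space.

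### 6.2. Every Luna datum occurs

Realize the datum by a space $X$ over an algebraic closure $\mathbb K$ of $\operatorname{Frac}W(k)$. Assume first that $X$ is principal. All finite $q_\beta$, computed over $k$, are $1$. So we can choose the $y_\beta$ over $W(k)$, with $y_\beta(e_{-\beta}v)=1$.

Write $X=Gx$ with $x$ admissible. We work over the integers $\mathcal O$ of a finite extension of $\operatorname{Frac}W(k)$, enlarged as needed.

*Integral vectors have admissible reduction.* Let $z$ be admissible over $\mathbb K$ and integral, with reduction $\bar z$. All $T$-weights of $z$ lie in $\Xi$, so there is a morphism
$$A\times R\to V^\circ_{\mathcal O},\qquad(a,u)\mapsto uaz.$$
Its composite with $\Psi$ is an isomorphism, because it is unitriangular with respect to height. Hence it is a closed immersion. Its image $\mathcal Y_z$ has generic fibre $Gz\cap V^\circ$ and special fibre $B^-\bar z$.

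Lifting elements of $G(k)$ to $G(\mathcal O)$ shows that $G\bar z\cap V^\circ\subset\mathcal Y_z$. So $\bar z$ is admissible.

*The vector $x$ can be made integral.* The extremal rays $\rho$ are linearly independent. Replacing $x$ by some $t*x$, we can therefore arrange that every $x_\rho$ is integral, with reduction different from $v$. We claim that $x$ is then integral.

Suppose not. Fix a cocharacter $\ell$ that is positive on $S$, and put
$$m(\varepsilon)=\min_{\gamma\ne0}\big(\operatorname{val}x_\gamma+\varepsilon\,\ell(\gamma)\big).$$
This increasing function vanishes at some $\varepsilon_0>0$. Choose a rational $\varepsilon>\varepsilon_0$ with $m(\varepsilon)<\varepsilon_0$, and a scalar $s$ of valuation $\varepsilon$.

Then $z=x(s)$ has the form $v+\pi\tilde w$, where $\operatorname{val}\pi=m(\varepsilon)>0$ and $\tilde w$ is integral with reduction $w\ne0$. We have $y(w)=0$. No depth of $w$ lies on an extremal ray, because the corresponding components of $z-v$ have valuation at least $\varepsilon$.

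Let $\gamma$ be a depth of $w$, so that $w_\gamma\notin M$. By Lemma 4.1, applied to $z$, $v$ and $\mathcal Y_v$, the vector $w_\gamma$ is invariant modulo $M$. Proposition 4.3, in case (U), puts us in the situation of Lemma 4.4.

By part (a) of that lemma, $\operatorname{pr}(z_F)\in U^-\operatorname{pr}(v)$ over $\mathbb K$. The construction above, applied to $\{\lambda_D,\lambda_{D'}\}$, shows that this orbit has a smooth closed $\mathcal O$-model whose special fibre is the corresponding orbit over $k$. So $\operatorname{pr}(w_F)$ is tangent to the latter, and so is its component $\operatorname{pr}(w_\gamma)$. Part (b) gives $w_\gamma\in M$, a contradiction.

*The reduction has the right invariants.* Let $\bar x$ be the reduction of $x$. By 3.2(a) and (c), $G\bar x$ has lattice $\Xi$ and cone $\mathcal C$. To find its colors, we restrict the $\bar x^\lambda$ to $\mathbb P_\alpha$, according to the type of $\alpha$ for $X$.

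- In type $(p)$ there are no zeros.
- In type $(b)$ we have $\alpha\notin\mathcal C$. So $\bar x^{\lambda_D}(u_\alpha(s))=1$, and there is a single simple zero, at infinity.
- In type $(a)$ the two restrictions are $1+bs$ and $1+b's$. We have $b\ne b'$, since $\bar x_\alpha\ne0$ and $y_\alpha(\bar x)=0$. So there are two distinct colors.
- In type $(2a)$ the restriction is $1+cs^2$ with $c\ne0$, which has two simple zeros. They belong to one color by (F1), since $\alpha\notin\Xi_p$.

Thus the types and the functionals $\delta_D^\alpha$ are those of $X$, and all exponents are $1$. By (F2) and (F3), the same roots share colors. So $G\bar x$ is untwisted and has the invariants of $X$.

For general $X$, apply this construction to $\hat X$. The torus $\mathbb T$ acts freely on the resulting space, because the weight lattice surjects onto its character group. The quotient is untwisted and has the invariants of $X$.

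Finally, the kernel of the central cover chosen in §2.1 acts trivially on the chart $\operatorname{Spec}k[\Xi][Y]$. So the action descends to the original group. ∎
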